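\documentclass[11pt,oneside,reqno]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear]{natbib}
\usepackage[breaklinks=true]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Wd}{\mathcal{W}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\cx}{\leq_{\mathrm{cx}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{A Lindeberg-Type Criterion for the Central Limit Theorem in Arbitrary Dimension with Applications to Wishart Matrices}
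\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We ask how many independent copies of a given random vector must be added before the sum can be coupled with a Gaussian vector with small relative error. For every isotropic distribution in every dimension, we show that this number lies between the orders $1/\lambda$ and $\log(1/\lambda)/\lambda$, where $\lambda$ is the signal-to-noise ratio at which one summand begins to be estimable in Gaussian noise. Both orders occur. The result comes from a two-sided bound for general independent summands, and it characterizes the families of distributions that obey the central limit theorem uniformly in the dimension. For $n$ isotropic $K$-sub-Gaussian summands in $\R^d$, we bound the Wasserstein-2 distance by $K\sqrt{d\log(eK)/n}$ up to a logarithmic factor, so that the sub-Gaussian constant replaces the Euclidean norm in earlier general bounds. As an application, the known Wasserstein rates for Wishart matrices and tensors extend, up to logarithms, to sub-Gaussian columns with dependent entries.

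\medskip

\noindent{\bf AMS 2020 subject classification:} 60F05, 60E15, 62E17, 94A17

\noindent{\bf Keywords and phrases:} Central limit theorem, convex order, Lindeberg condition, matrix entropy, Wasserstein distance, Wishart matrix

\section{Introduction and Main Results}\label{sec1}

Let $\xi_1,\dots,\xi_n$ be independent centered random variables whose variances are uniformly small and add up to one. By the Lindeberg--Feller theorem, their sum is asymptotically standard normal exactly when
\[
\sum_{k=1}^n\E[\xi_k^21_{\{|\xi_k|>\eps\}}]\to0\quad\text{for every }\eps>0.
\]
One can therefore decide whether the sum is Gaussian by examining one summand at a time. This paper studies the same question for random vectors whose dimension may be much larger than $n$.

Let $X$ be a random vector in $\R^d$ that is isotropic, meaning that $\E X=0$ and $\Cov(X)=I_d$. Let $W=n^{-1/2}\sum_{k=1}^nX_k$, where the $X_k$ are independent copies of $X$, and let $Z\sim N(0,I_d)$. Write $\Wd(W,Z)$ for the infimum of $(\E|W-Z|^2)^{1/2}$ over all couplings. \citet{Zh18} proved that
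\begin{equation}\label{zhai}
\Wd(W,Z)\leq C\beta\sqrt{d/n}\,\log(en)\qquad\text{if }|X|\leq\beta.
\end{equation}
The logarithm was reduced by \citet{EMZ20} and removed by \citet{Bo20}. \citet{FK22} obtained a fourth-moment Wasserstein bound for exchangeable pairs and asked for the correct dependence on $d$. For independent summands, sharp fourth-moment bounds have since been given by \citet{FSWW26}; see \citet{Li26} and \citet{Zhi26} for convex sets. These are worst-case results. A Wasserstein bound that depends only on $|X|$ cannot be better than $d/\sqrt n$ when $|X|=\sqrt d$, as the uniform distribution on $\{\pm\sqrt d\,e_i\}$ shows. Such a bound improves on the trivial estimate $\sqrt{2d}$ only if $n\gg d$.

Many distributions do much better. Under a Poincar\'e inequality the rate is $\sqrt{d/n}$ (\citet{CFP19}). For Wishart matrices of size $m$ we have $d\asymp m^2$, but the rate is $\sqrt{m^3/n}$ rather than $\sqrt{m^4/n}$ (\citet{BG18}, \citet{NZ22}, \citet{Mi22}, \citet{FK22}). Each of these improvements uses a special structure, such as a functional inequality, a regular transport map or independent entries. We identify the property of a general summand that determines when the Gaussian approximation sets in.

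\medskip

\textbf{Basic setting.}\quad
Let $\xi_1,\dots,\xi_n$ be independent centered random vectors in $\R^d$, and put
\[
W=\sum_{k=1}^n\xi_k,\qquad \Sigma=\Cov(W),\qquad Z\sim N(0,\Sigma),\qquad \Delta=\frac1d\,\Wd^2(W,Z).
\]
If $\Sigma=I_d$, then $\Delta\leq2$, and $\Delta$ is small exactly when $W$ and $Z$ can be coupled with small relative error. Throughout, $G$ is a standard Gaussian vector independent of everything else, $\preceq$ is the positive semidefinite order, and $C,c$ are positive universal constants unless stated otherwise. Our substitute for Lindeberg's truncated variance is
\[
L(\kappa)=\frac1d\sum_{k=1}^n\E\,\big|\E[\xi_k\,|\,\xi_k+\kappa G]\big|^2,\qquad\kappa>0.
\]
It measures how much of the variance can be recovered when each summand is observed on its own, in noise of size $\kappa$ per coordinate. In high dimensions it can be small even if every $|\xi_k|$ is far larger than $\kappa$. The results of this section are proved in Section~\ref{sec3.1}.

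\begin{theorem}[Two-sided Lindeberg-type bound]\label{t1}
Suppose that $\Sigma\preceq I_d$. Then, for all $n$, $d$ and $\kappa>0$,
\[
\frac12L(\kappa)-\frac1{\kappa^2}\;\leq\;\Delta\;\leq\;C\Big\{L(\kappa)+\big(\kappa^2\log(e+n\kappa^2)\big)^{1/3}\Big\}.
\]
\end{theorem}

\begin{remark}
Consider a triangular array in which $d$ depends on $n$ in any way. For $\Delta\to0$ it is sufficient that $L(\kappa_n)\to0$ for some $\kappa_n=o(1/\sqrt{\log n})$, and it is necessary that $L(\kappa_n)\to0$ for every $\kappa_n\to\infty$. No density, and no moment beyond the second, is assumed. The lower bound is a short application of standard information inequalities. The substance of the theorem is that this obstruction is the only one, up to the logarithm.
\end{remark}

\medskip

\textbf{Identically distributed summands.}\quad
Let $X$ be isotropic, take $\xi_k=X_k/\sqrt n$, and write $\Delta_n(X)$ for $\Delta$. Define
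\[
r_X(\lambda)=\frac1d\,\E\,\big|\E[X\,|\,\sqrt\lambda X+G]\big|^2,\qquad
\lambda_\delta=\sup\{\lambda\geq0:r_X(\lambda)\leq\delta\}.
\]
The function $r_X$ increases from $0$ to $1$, and $\lambda_\delta$ is the signal-to-noise ratio at which a fraction $\delta$ of the variance of $X$ becomes recoverable. Since $L(\kappa)=r_X(1/(n\kappa^2))$, Theorem~\ref{t1} determines the required sample size.

\begin{corollary}[Sample size for an arbitrary distribution]\label{c1}
For every isotropic $X$ in every dimension and every $\delta\in(0,1/2]$,
\[
\Delta_n(X)\geq\frac\delta4\quad\text{if }n\leq\frac{\delta}{4\lambda_\delta},
\qquad\qquad
\Delta_n(X)\leq C\delta\quad\text{if }n\geq\frac{\log(e+1/\lambda_\delta)}{\delta^3\lambda_\delta}.
\]
\end{corollary}

For uniform statements the logarithm plays no role, and we obtain an exact characterization. We call $X$ \emph{$K$-sub-Gaussian} if $\E e^{u\cdot X}\leq e^{K^2|u|^2/2}$ for all $u\in\R^d$.

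\begin{corollary}[Dimension-free central limit theorem]\label{c2}
Let $\mathcal F$ be a family of isotropic random vectors of arbitrary dimensions. The following are equivalent.
\begin{enumerate}
\item[(i)] $\sup_{X\in\mathcal F}\Delta_n(X)\to0$ as $n\to\infty$.
\item[(ii)] $\sup_{X\in\mathcal F}r_X(\lambda)\to0$ as $\lambda\to0$.
\item[(iii)] For every $\delta>0$ there is a $K$ such that each $X\in\mathcal F$, of dimension $d$ say, can be coupled with a $K$-sub-Gaussian vector $X'$ so that $\E|X-X'|^2\leq\delta d$.
\end{enumerate}
\end{corollary}

In dimension one, (iii) says that the variables $X^2$ are uniformly integrable, which is the classical condition. For sub-Gaussian summands we can also find the rate of convergence, which makes the result useful for the unnormalized distance.

\begin{theorem}[Wasserstein bound for sub-Gaussian summands]\label{t2}
Let $X_1,\dots,X_n$ be i.i.d.\ $K$-sub-Gaussian vectors with covariance matrix $\Sigma\succeq I_d$. Let $W=n^{-1/2}\sum_kX_k$, $Z\sim N(0,\Sigma)$ and $\ell=K^2\log(eK^2)$. Then
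\[
\Wd(W,Z)\leq C\sqrt{\frac{\ell\tr(\Sigma)}{n}}\,\log\Big(e+\frac n\ell\Big).
\]
\end{theorem}

\begin{remark}\label{r1}
If $X$ is isotropic and $|X|\leq\beta$, we may take $\ell\leq C\beta^2$ (see \eqref{ks}), so Theorem~\ref{t2} contains \eqref{zhai} up to the constant. In this case $\beta\geq\sqrt d$, whereas $K$ can be of any order down to one. For bounded $K$ we obtain $\sqrt{d/n}\,\log(en)$ with no relation between $n$ and $d$. Up to the logarithm, this is the rate for independent coordinates.
\end{remark}

\medskip

\textbf{Optimality of the bounds.}\quad
The next result shows that the logarithmic gap in Corollary~\ref{c1} cannot be closed from either side.

\begin{proposition}\label{p1}
{\rm(a)} Let $a\geq2$, and let $X$ have i.i.d.\ coordinates that equal $\pm a$ with probability $1/(2a^2)$ each and $0$ otherwise. Then $X$ is $K$-sub-Gaussian with $K^2\log(eK^2)\leq Ca^2$, and
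\[
r_X(a^{-2}\log a)\leq1/a,\qquad\Delta_n(X)\geq c\min\{1,a^2/n\}\quad\text{for all }n.
\]
{\rm(b)} For every integer $M\geq2$ there is an isotropic $X$ with $r_X(10/M)>1/2$ and $\Delta_n(X)\leq M/n$ for all $n$.
\end{proposition}

Part (a) also shows that, for $n\geq\ell$, Theorem~\ref{t2} has the correct dependence on $K$, $d$ and $n$, apart from the factor $\log(e+n/\ell)$. We do not know whether that factor can be removed. It is absent in the special cases treated by \citet{Bo20} and \citet{CFP19}.

\medskip

\textbf{Method of proof.}\quad
In the exchangeable pair approach, the effect of one summand is described by a matrix $DD^\top$, where $D$ is the increment. Its operator norm is $|D|^2$, and this is how the dimension enters. We use a different matrix. Write $\xi\cx\kappa G$ if $\E\varphi(\xi)\leq\E\varphi(\kappa G)$ for all convex $\varphi$. In that case, adding $\xi$ to Gaussian noise has the same effect as adding a conditionally Gaussian vector whose covariance matrix has operator norm at most $\kappa^2$, however large $|\xi|$ is (Lemma~\ref{l1}). This matrix is correlated with the noise. A matrix entropy inequality shows that the correlation fades once the noise has variance of order $\kappa^2\log(e+n\kappa^2)$. The same noise can then be used to replace all the summands, one after another.

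Several ingredients are due to others. The entropic coupling in Lemma~\ref{l1} follows an idea of \citet{HST26}, who used it to solve Talagrand's convexity problem. Combining Caffarelli's theorem with a martingale representation goes back to \citet{Ha04}, and martingale embeddings were applied to the central limit theorem by \citet{EMZ20}. The replacement scheme is Lindeberg's, arranged as in \citet{Zh18}. To pass from sub-Gaussianity to the convex order we use the following theorem of \citet{vH25}, which rests on Talagrand's majorizing measure theorem: there is a universal $C_0\geq1$ such that
\begin{equation}\label{vh}
X\cx C_0KG\qquad\text{for every $K$-sub-Gaussian vector $X$.}
\end{equation}
Theorem~\ref{t1} and Corollary~\ref{c1} do not depend on \eqref{vh}.

\section{Applications}\label{sec2}

We give two applications in which the coordinates of a summand are dependent and need not have a density. The proofs are in Section~\ref{sec3.2}.

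\subsection{Wishart matrices and tensors}

Let $Y_1,\dots,Y_n$ be i.i.d.\ random vectors in $\R^m$ and let $p\geq2$. Fix a set $\mathcal I\subset\{1,\dots,m\}^p$, and let $W$ be the vector with entries
\[
W_{i_1\dots i_p}=\frac1{\sqrt n}\sum_{k=1}^n\big(Y_{k,i_1}\cdots Y_{k,i_p}-\E[Y_{k,i_1}\cdots Y_{k,i_p}]\big),\qquad(i_1,\dots,i_p)\in\mathcal I.
\]
For $p=2$ these are entries of a centered Wishart matrix of size $m$ and degree $n$. The rate $\sqrt{m^{2p-1}/n}$ was obtained by \citet{NZ22} for Gaussian columns. \citet{FK22} obtained it for i.i.d.\ entries, for smooth test functions and, when $p=2$, in the Wasserstein-1 distance. \citet{BG18} raised the question of dependent entries, and \citet{Mi22} treated columns that are unconditional and uniformly log-concave. We need no structure beyond sub-Gaussian marginals.

\begin{theorem}\label{t3}
Suppose that $Y_1$ is $R$-sub-Gaussian with $R\geq1$. Let $\Sigma=\Cov(W)$ and $Z\sim N(0,\Sigma)$. Then
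\begin{equation}\label{w1}
\Wd(W,Z)\leq C\Big\{m^{p/2}\Big(\frac{m^{p-1}\log(em)}{n}\Big)^{1/6}+e^{-m/5}\Big\}.
\end{equation}
If in addition all eigenvalues of $\Sigma$ are at least $1/R$, then
\begin{equation}\label{w2}
\Wd(W,Z)\leq C\Big\{\sqrt{\frac{m^{2p-1}\log(em)}{n}}\,\log(e+n)+e^{-m/5}\Big\}.
\end{equation}
Here $C$ depends only on $p$ and $R$.
\end{theorem}

The exponent $2p-1$ has a simple meaning: the dimension is at most $m^p$, and the squared sub-Gaussian constant of a truncated summand is $O(m^{p-1})$.

\begin{remark}\label{r2}
By \eqref{w1}, we have $\Wd^2(W,Z)=o(m^p)$ as $m\to\infty$ once $n\gg m^{p-1}\log m$. This is sharp up to the logarithm. Indeed, for independent random signs and $\mathcal I=\{i_1<\dots<i_p\}$, Theorem~\ref{t1} gives $\Delta\geq1/8$ whenever $n\leq\binom mp/(32m)$. We do not claim that the exponent in \eqref{w2} is optimal for $p\geq3$. See \citet{KMW24} and \citet{DK26} for sharper thresholds in Gaussian models.
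\end{remark}

\subsection{Negatively associated vectors}

A random vector is negatively associated if increasing functions of disjoint sets of its coordinates have nonpositive covariance (\citet{JP83}). Examples include the indicator vectors of uniform spanning trees and of determinantal point processes on finite sets (\citet{Ly03}).

\begin{theorem}\label{t4}
Let $X_1,\dots,X_n$ be independent negatively associated vectors with values in $[0,1]^d$. Let $W=n^{-1/2}\sum_k(X_k-\E X_k)$ and $Z\sim N(0,\Cov(W))$. Then $\Wd^2(W,Z)\leq Cd\,n^{-1/3}$.
\end{theorem}

For instance, the edge counts of $n$ independent uniform spanning trees can be coupled with a Gaussian field so that, after normalization, the mean squared error per edge is $O(n^{-1/3})$, uniformly over all finite connected graphs.

\section{Proofs}

\subsection{Proofs of main results}\label{sec3.1}

For $T\succeq0$ we write $P_Tf(x)=\E f(x+T^{1/2}G)$, and we abbreviate $P_{tI_d}$ to $P_t$. Let $\mathcal H$ be the class of functions on $\R^d$ with a $1$-Lipschitz gradient. It is preserved by each $P_T$. We use $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_{H.S.}$ for the Hilbert--Schmidt inner product and norm. For $0\preceq S\preceq\kappa^2I_d$ with eigenvalues $s_1,\dots,s_d$, put
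\[
\mathcal E_\kappa(S)=\sum_{i=1}^ds_i\log(\kappa^2/s_i),
\]
where terms with $s_i=0$ are zero. The first lemma is the representation on which everything rests.

\begin{lemma}\label{l1}
Let $\xi\cx\kappa G$ and $S=\Cov(\xi)$. There are a standard Gaussian vector $G_0$ and a random symmetric matrix $A$, in general dependent on each other, such that $0\preceq A\preceq\kappa^2I_d$, $\E A=S$ and
\begin{equation}\label{rep}
\xi+\kappa G\ \overset{d}{=}\ \kappa G_0+A^{1/2}G,
\end{equation}
where on each side $G$ is independent of the other variables.
\end{lemma}

\begin{proof}
We may take $\kappa=1$. The identity $\E A=S$ follows from \eqref{rep} by comparing covariances. The admissible laws of $(G_0,A)$ form a weakly compact set, so the set of laws of $\xi$ for which \eqref{rep} is possible is weakly closed. Conditional expectations of $\xi$ given finite partitions approximate $\xi$, and they are dominated by $G$ by Jensen's inequality. We may thus assume that $\xi$ takes finitely many values $y_i$, with probabilities $p_i>0$.

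\emph{Step 1: a coupling with log-concave conditional laws.}
Fix $\eta>0$. For $a_i\in\R$ and $v_i\in\R^d$, define the convex function $\psi(x)=\log\sum_ip_ie^{a_i+v_i\cdot x}$ and put
\[
\Phi(a,v)=\E\psi(G)-\sum_ip_i(a_i+v_i\cdot y_i)+\frac\eta2\sum_ip_i|v_i|^2.
\]
Let $H_0=-\sum_ip_i\log p_i$. Since $\E\psi(G)\geq\E\psi(\xi)\geq\sum_ip_i(\log p_i+a_i+v_i\cdot y_i)$, we have
\begin{equation}\label{coer}
\Phi(a,v)\geq-H_0+\frac\eta2\sum_ip_i|v_i|^2.
\end{equation}
Adding a constant to all the $a_i$ does not change $\Phi$, so we may impose $\sum_ip_ia_i=0$. On a sublevel set of $\Phi$, the $v_i$ are bounded by \eqref{coer}. Then the $a_i$ are bounded too, because $\E\psi(G)\geq\psi(0)\geq\max_i(a_i+\log p_i)$. Hence $\Phi$ has a minimizer. Since $\Phi(0,0)=0$, it satisfies $\sum_ip_i|\eta v_i|^2\leq2\eta H_0$.

At the minimizer, put $\pi_i(x)=p_ie^{a_i+v_i\cdot x-\psi(x)}$, so that $\sum_i\pi_i=1$. The first-order conditions are
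\[
\E\pi_i(G)=p_i,\qquad\E[G\pi_i(G)]=p_i(y_i-\eta v_i).
\]
Let $\gamma$ be the standard Gaussian measure. Then $\nu_i=p_i^{-1}\pi_i\gamma$ is a probability measure with mean $y_i-\eta v_i$, its density with respect to $\gamma$ is log-concave, and $\sum_ip_i\nu_i=\gamma$.

\emph{Step 2: completing the conditional laws to Gaussians.}
By the contraction theorem of \citet{Ca00}, there is a convex function $\varphi_i$ with $0\preceq\Hess\varphi_i\preceq I_d$ a.e.\ whose gradient pushes $\gamma$ to $\nu_i$. Let $J$ have law $(p_i)$, and let $B,B'$ be standard Brownian motions, all three independent. Then $G_0=\nabla\varphi_J(B_1)$ is standard Gaussian, and It\^o's formula gives
\[
G_0=y_J-\eta v_J+\int_0^1\Gamma_u\,dB_u,\qquad\Gamma_u=(P_{1-u}\Hess\varphi_J)(B_u),\quad0\preceq\Gamma_u\preceq I_d.
\]
Put $A=\int_0^1(I_d-\Gamma_u^2)\,du$ and $V=\int_0^1(I_d-\Gamma_u^2)^{1/2}dB'_u$. Given $(J,B)$, the law of $V$ is $N(0,A)$. By L\'evy's characterization, $\int_0^1\Gamma_u\,dB_u+V$ is standard Gaussian and independent of $J$. So $G_0+V$ has the laws of both sides of \eqref{rep}, with $y_J-\eta v_J$ in place of $\xi$. As $\E|\eta v_J|^2\leq2\eta H_0$, letting $\eta\to0$ finishes the proof.
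\end{proof}

Next we control the dependence between $A$ and the noise. The exponential decay of matrix entropy used below is known; see \citet{CT14} and \citet{CHT17} for the general theory. We include the short argument.

\begin{lemma}\label{l2}
Let $G_0$ be standard Gaussian, and let $A$ be a random matrix with $0\preceq A\preceq\kappa^2I_d$ and $\E A=S$. For $\rho\in(0,1]$, put $G_\rho=\rho G_0+\sqrt{1-\rho^2}\,G$. If $H=H(G_\rho)$ is a symmetric matrix with $\|H\|_{op}\leq1$, then for $s\in(0,1]$,
\[
\E\langle A-S,H\rangle\leq\frac{\rho^2}{s}\,\mathcal E_\kappa(S)+s\,\E\tr(SH^2).
\]
\end{lemma}

\begin{proof}
By adding $\eta I_d$ to $A$ and $\eta$ to $\kappa^2$ and letting $\eta\to0$, we may assume $A\succeq\eta I_d$. Let $F_0(x)=\E[A\,|\,G_0=x]$ and $F_\tau(x)=\E F_0(e^{-\tau}x+\sqrt{1-e^{-2\tau}}\,G)$. Put
\[
D(\tau)=\E\tr\big(F_\tau(G)\log F_\tau(G)\big)-\tr(S\log S).
\]
Since $F_\tau\preceq\kappa^2I_d$ and $\E F_\tau(G)=S$, we have $D(\tau)\leq\mathcal E_\kappa(S)$. Also $D(\tau)\to0$ as $\tau\to\infty$. For $\tau>0$, Gaussian integration by parts gives
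\[
-D'(\tau)=\sum_{i=1}^d\E\,q\big(F_\tau(G),\partial_iF_\tau(G)\big),\qquad
q(U,V)=\int_0^\infty\tr\big[\{V(U+uI_d)^{-1}\}^2\big]\,du.
\]
The function $q$ is jointly convex in the positive definite matrix $U$ and the symmetric matrix $V$ (\citet[Theorem 3]{Li73}), and it is quadratic in $V$. Now $F_{\tau+v}$ is a Gaussian average of $F_\tau$, and $\partial_iF_{\tau+v}$ is $e^{-v}$ times the same average of $\partial_iF_\tau$. By Jensen's inequality, $-D'(\tau+v)\leq-e^{-2v}D'(\tau)$. Integrating over $v>0$ yields $2D(\tau)\leq-D'(\tau)$, and hence
\begin{equation}\label{decay}
D(\tau)\leq e^{-2\tau}\mathcal E_\kappa(S).
\end{equation}

Take $e^{-\tau}=\rho$ and write $F=F_\tau(G_\rho)=\E[A\,|\,G_\rho]$. Klein's inequality states that $\tr(FU)\leq\tr(F\log F-F)+\tr e^U$ for symmetric $U$. We apply it with $U=\log S+sH$. By the Golden--Thompson inequality, and since $e^x\leq1+x+x^2$ on $[-1,1]$,
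\[
\tr e^U\leq\tr(Se^{sH})\leq\tr(S)+s\langle S,H\rangle+s^2\tr(SH^2).
\]
Taking expectations and using $\E F=S$, we obtain $s\,\E\langle F-S,H\rangle\leq D(\tau)+s^2\,\E\tr(SH^2)$. The lemma now follows from \eqref{decay}.
\end{proof}

Together, the two lemmas bound the cost of replacing one summand by a Gaussian vector. The bound does not involve $|\xi|$.

\begin{lemma}\label{l3}
Let $\xi\cx\kappa G$, $S=\Cov(\xi)$, $t\geq\kappa^2$ and $s\in(0,1]$. Let $f=P_th$ with $h\in\mathcal H$. Then, for every $x\in\R^d$,
\[
\E P_tf(x+\xi)-P_SP_tf(x)\leq\frac{\kappa^2}{2t}\Big(\frac{\mathcal E_\kappa(S)}s+\tr(S)\Big)+\frac s2\,P_t\big[\tr\{S(\Hess f)^2\}\big](x).
\]
\end{lemma}

\begin{proof}
Let $U\succeq0$ be a fixed matrix. Gaussian integration by parts gives
\[
\partial_{ijkl}f(y)=\frac1t\,\E\big[\partial_{ik}h(y+\sqrt tG)(G_jG_l-\delta_{jl})\big].
\]
Here we have deliberately left on $h$ one index from each of the pairs $(i,j)$ and $(k,l)$. With $Q=\Hess h(y+\sqrt tG)$, we have $\|Q\|_{op}\leq1$ and therefore
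\[
\Big|\sum_{i,j,k,l}U_{ij}U_{kl}\partial_{ijkl}f(y)\Big|=\frac1t\,\big|\E[(UG)^\top Q(UG)-\tr(UQU)]\big|\leq\frac2t\|U\|_{H.S.}^2.
\]
A second-order Taylor expansion of $u\mapsto P_{uU}f(y)$ on $[0,1]$ now gives
\begin{equation}\label{taylor}
\Big|P_Uf(y)-f(y)-\frac12\langle U,\Hess f(y)\rangle\Big|\leq\frac{\|U\|_{H.S.}^2}{4t}.
\end{equation}

Take $(G_0,A)$ from Lemma~\ref{l1}. Put $\rho=\kappa/\sqrt t$ and $V=\sqrt t\,G_\rho=\kappa G_0+\sqrt{t-\kappa^2}\,G$. By \eqref{rep},
\[
\E P_tf(x+\xi)=\E(P_Af)(x+V),\qquad P_SP_tf(x)=\E(P_Sf)(x+V).
\]
Apply \eqref{taylor} with $U=A$ and with $U=S$. Both $\E\|A\|_{H.S.}^2$ and $\|S\|_{H.S.}^2$ are at most $\kappa^2\tr(S)$. So the difference of the two expectations is at most
\[
\frac12\E\langle A-S,\Hess f(x+V)\rangle+\frac{\kappa^2\tr(S)}{2t}.
\]
Since $\|\Hess f\|_{op}\leq1$, Lemma~\ref{l2} completes the proof.
\end{proof}

The class $\mathcal H$ is rich enough to control $\Wd$. The next lemma is a form of the comparison between Zolotarev and Wasserstein distances (cf.\ \citet{BB25}), with an additional gradient estimate.

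\begin{lemma}\label{l4}
Let $U,V$ be square-integrable random vectors and $w=\Wd(U,V)$. There is an $h\in\mathcal H$ such that $\E h(V)-\E h(U)\geq w^2/4$ and $\E|\nabla h(U)|^2\leq w^2$.
\end{lemma}

\begin{proof}
Couple $U$ and $V$ optimally. Then $V\in\partial\varphi(U)$ a.s.\ for some lower semicontinuous convex function $\varphi$. Its Moreau envelope $\psi(z)=\min_x\{\varphi(x)+|z-x|^2/2\}$ is convex, belongs to $\mathcal H$, and satisfies $\nabla\psi(U+V)=V$. Put $h(z)=\{\psi(2z)-|z|^2\}/2$. Its Hessian lies between $-I_d$ and $I_d$, so $h\in\mathcal H$. With $M=(U+V)/2$ and $D=(V-U)/2$, we have $\nabla h(M)=D$. Hence $|\nabla h(U)|\leq2|D|$ and
\[
h(V)-h(U)=\int_{-1}^1\nabla h(M+uD)\cdot D\,du\geq\int_{-1}^1(1-|u|)|D|^2\,du=|D|^2.
\]
Both claims follow, because $\E|D|^2=w^2/4$.
\end{proof}

We can now treat summands that are dominated in the convex order.

\begin{proposition}\label{p2}
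In the basic setting, suppose that $\tr(\Sigma)\leq4d$ and that $\xi_k\cx\kappa G$ for all $k$. Then $\Delta\leq C(\kappa^2\log(e+n\kappa^2))^{1/3}$.
\end{proposition}

\begin{proof}
Put $b=e+n\kappa^2$ and $\eps=\kappa^2\log b$. Since $\Delta\leq8$, we may assume $\eps\leq1$. Let $s=t=\eps^{1/3}$, so that $t\geq\kappa^2$. Let $S_k=\Cov(\xi_k)$. The inequality $x\log(\kappa^2/x)\leq x\log b+\kappa^2/b$, summed over the $nd$ eigenvalues of $S_1,\dots,S_n$, gives $\sum_k\mathcal E_\kappa(S_k)\leq5d\log b$.

Choose $h$ by Lemma~\ref{l4} for $U=Z+\sqrt{2t}\,G$ and $V=W+\sqrt{2t}\,G$. Replace the $\xi_k$ one at a time by independent $N(0,S_k)$ vectors. At each step we condition on the other summands, apply Lemma~\ref{l3}, and use $\tr\{S_k(\Hess f)^2\}\leq\tr(S_k)$. This yields
\[
\frac14\Wd^2(U,V)\leq\frac{\kappa^2}{2t}\Big(\frac{5d\log b}{s}+4d\Big)+2sd\leq7d\,\eps^{1/3}.
\]
Finally, $\Wd(W,Z)\leq\Wd(U,V)+2\sqrt{2td}$.
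\end{proof}

The last lemma plays the role of truncation in the classical proof.

\begin{lemma}\label{l5}
For every centered square-integrable $\xi$ and every $\kappa>0$, there is a function $\xi'$ of $\xi$ such that $\xi'\cx\kappa G$ and $\E|\xi-\xi'|^2\leq\E|\E[\xi\,|\,\xi+\kappa G]|^2$.
\end{lemma}

\begin{proof}
Let $B$ be a Brownian motion independent of $\xi$, and put $\theta_u=u\xi+B_u$ and $a_u=\E[\xi\,|\,\theta_u]$. Since $\theta_u$ is a sufficient statistic for $\xi$ given $(\theta_v)_{v\leq u}$, the process $a$ is a martingale. By the innovation theorem (\citet[Chapter 7]{LS01}), $\widetilde B_u=\theta_u-\int_0^ua_v\,dv$ is a standard Brownian motion. Put $\lambda=\kappa^{-2}$ and $\xi'=\E[\widetilde B_\lambda/\lambda\,|\,\xi]$. As $\widetilde B_\lambda/\lambda\sim N(0,\kappa^2I_d)$, Jensen's inequality gives $\xi'\cx\kappa G$. Moreover,
\[
\xi-\xi'=\frac1\lambda\int_0^\lambda\E[a_v\,|\,\xi]\,dv,\qquad\text{so}\qquad\E|\xi-\xi'|^2\leq\sup_{v\leq\lambda}\E|a_v|^2=\E|a_\lambda|^2.
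\]
It remains to note that $(\xi,\theta_\lambda/\lambda)$ has the law of $(\xi,\xi+\kappa G)$.
\end{proof}

We will use the following stability estimate. Let $(\xi_k,\xi'_k)$ be independent centered pairs, and define $W',Z'$ from the $\xi_k'$ as in the basic setting. Couple $(Z,Z')$ as a Gaussian pair with the covariance of $(W,W')$. Then
\begin{equation}\label{stab}
\Wd(W,Z)\leq\Wd(W',Z')+2\Big(\sum_{k=1}^n\E|\xi_k-\xi'_k|^2\Big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t1}]
For the upper bound, take $\xi'_k$ from Lemma~\ref{l5}. These vectors are independent and centered, and $\sum_k\E|\xi_k-\xi_k'|^2\leq dL(\kappa)\leq d$. In particular $\E|W'|^2\leq4d$. The bound follows from \eqref{stab} and Proposition~\ref{p2}.

For the lower bound, write $I(\cdot\,;\cdot)$ for mutual information. The formula of \citet{GSV05} states that, for square-integrable $\xi$,
\begin{equation}\label{immse}
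I(\xi;\sqrt s\,\xi+G)=\frac12\int_0^s\Big\{\E|\xi|^2-\E\big|\E[\xi\,|\,\sqrt u\,\xi+G]\big|^2\Big\}\,du,
\end{equation}
and the integrand is nonincreasing in $u$. Take $s=2/\kappa^2$. The chain rule and the data processing inequality, followed by \eqref{immse}, give
\[
I(W;\sqrt sW+G)\leq\sum_{k=1}^nI(\xi_k;\sqrt s\,\xi_k+G)\leq\frac s2\tr(\Sigma)-\frac s4\,dL(\kappa).
\]
On the other hand,
\[
I(W;\sqrt sW+G)=\frac12\log\det(I_d+s\Sigma)-\mathrm{KL}\big(\sqrt sW+G\,\big\|\,\sqrt sZ+G\big).
\]
The first term is at least $s\tr(\Sigma)/2-s^2d/4$, because $\Sigma\preceq I_d$. The relative entropy is at most $s\Wd^2(W,Z)/2$, by its joint convexity. Comparing the two estimates gives $L(\kappa)/2\leq\Delta+s/2$, as claimed.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c1} and \ref{c2}]
With $\kappa^2=1/(n\lambda)$, Theorem~\ref{t1} reads
\begin{equation}\label{iid}
\frac12r_X(\lambda)-n\lambda\leq\Delta_n(X)\leq C\Big\{r_X(\lambda)+\Big(\frac{\log(e+1/\lambda)}{n\lambda}\Big)^{1/3}\Big\}.
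\end{equation}
Corollary~\ref{c1} follows by letting $\lambda\downarrow\lambda_\delta$ on the left and $\lambda\uparrow\lambda_\delta$ on the right. The equivalence of (i) and (ii) is also immediate from \eqref{iid}. Lemma~\ref{l5} shows that (ii) implies (iii), since $X'\cx KG$ makes $X'$ $K$-sub-Gaussian. If (iii) holds and $\delta\leq1$, then \eqref{vh}, \eqref{stab} and Proposition~\ref{p2} give $\Delta_n(X)\leq8\delta+C_Kn^{-1/3}$, with $C_K$ depending only on $K$. This implies (i).
\end{proof}

For Theorem~\ref{t2} we let the noise grow with the number of summands already replaced, and we use the gradient estimate in Lemma~\ref{l4}.

\begin{proof}[Proof of Theorem~\ref{t2}]
Replacing $K$ by $C_0K$ changes the bound by at most a constant factor. By \eqref{vh} we may thus assume $X_1\cx KG$. Note that $K\geq1$ and $\mathcal E_K(\Sigma)\leq\tr(\Sigma)\log K^2$, since $\Sigma\succeq I_d$. Put $j_0=\lceil2\ell\rceil$, $\Lambda=\log(e+n/\ell)$, $s=1/(128\Lambda)$ and
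\[
U_k=X_1+\dots+X_k+\sqrt{j_0+n-k}\;\Sigma^{1/2}G,\qquad0\leq k\leq n.
\]
Let $w=\max_k\Wd(U_0,U_k)$, attained at $k^*$, and choose $h$ by Lemma~\ref{l4} for the pair $(U_0,U_{k^*})$. As $\nabla h$ is $1$-Lipschitz, $\E|\nabla h(U_k)|^2\leq(2w)^2$ for every $k$.

Fix $k\geq1$. Put $j=j_0+n-k$, $t=j/2$ and $T=j\Sigma-tI_d$. Then $t\geq K^2$ and $T\succeq j\Sigma/2\succeq tI_d$. So $f=P_Th$ belongs to $P_t\mathcal H$, and $P_tf=P_{j\Sigma}h$. With $x=X_1+\dots+X_{k-1}$,
\[
\E h(U_k)-\E h(U_{k-1})=\E\big[P_tf(x+X_k)-P_\Sigma P_tf(x)\big].
\]
Since $\Hess f(y)\,T^{1/2}=\E[\nabla h(y+T^{1/2}G)G^\top]$, Bessel's inequality gives
\[
\tr\{\Sigma(\Hess f)^2\}\leq\frac2j\|\Hess f\cdot T^{1/2}\|_{H.S.}^2\leq\frac2jP_T(|\nabla h|^2).
\]
Applying Lemma~\ref{l3} conditionally on $x$, we obtain
\begin{align*}
\E h(U_k)-\E h(U_{k-1})&\leq\frac{\ell\tr(\Sigma)}{js}+\frac sj\,\E|\nabla h(U_k-X_k)|^2\\
&\leq\frac1j\Big\{\frac{\ell\tr(\Sigma)}s+8sw^2+2s\tr(\Sigma)\Big\}.
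\end{align*}
Now sum over $k\leq k^*$. The sum of the factors $1/j$ is at most $1/j_0+\log(1+n/j_0)\leq2\Lambda$. Therefore
\[
\frac{w^2}4\leq C\Lambda^2\ell\tr(\Sigma)+\frac{w^2}8.
\]
The theorem follows, because $\sqrt n\,\Wd(W,Z)\leq w+2\sqrt{j_0\tr(\Sigma)}$.
\end{proof}

\begin{proof}[Proof of Remark~\ref{r1} and Proposition~\ref{p1}]
Let $Y$ be a centered random variable with variance one and $|Y|\leq\beta$. Put $b=\log(e\beta^2)$ and $x=|u|\beta$. If $x\leq b/2$, then $\E e^{uY}\leq1+u^2e^x/2\leq\exp(\beta u^2)$. Otherwise $\log\E e^{uY}\leq x\leq2x^2/b$. Hence $Y$ is $K$-sub-Gaussian with
\begin{equation}\label{ks}
K^2=\frac{C\beta^2}{\log(e\beta^2)},\qquad\text{so that}\qquad K^2\log(eK^2)\leq C'\beta^2
\end{equation}
for a universal $C'$. Applied to one-dimensional marginals, this proves Remark~\ref{r1}. Applied to the independent coordinates, it proves the first claim in (a).

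To bound $r_X$ in (a) we may take $d=1$. Put $\lambda=a^{-2}\log a$. The density of $\sqrt\lambda X+G$ with respect to $N(0,1)$ is at least $\P(X=0)\geq3/4$. So, by Bayes' formula and with $X'$ an independent copy of $X$,
\[
r_X(\lambda)\leq\frac43\,\E\big[XX'e^{\lambda XX'}\big]=\frac{4\sinh(\log a)}{3a^2}\leq\frac1a.
\]
The lower bound on $\Delta_n(X)$ holds because $W$ takes values in $(a/\sqrt n)\mathbb Z^d$.

For (b), let $d=M^2$ and split the coordinates into $M$ blocks of size $M$. Let $X$ have i.i.d.\ $N(0,M)$ entries on one uniformly chosen block and vanish elsewhere. Given the blocks chosen by the $n$ summands, $W$ is Gaussian with variance $MN_i/n$ on block $i$, where $N_i\sim\mathrm{Bin}(n,1/M)$. Hence
\[
\Delta_n(X)\leq\E\big(\sqrt{MN_1/n}-1\big)^2\leq\E(MN_1/n-1)^2\leq M/n.
\]
By \eqref{immse}, and by conditioning on the block,
\[
\frac{\lambda M^2}2\{1-r_X(\lambda)\}\leq I(X;\sqrt\lambda X+G)\leq\log M+\frac M2\log(1+\lambda M).
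\]
For $\lambda=10/M$ this gives $1-r_X(\lambda)\leq(1+\log11)/10<1/2$.
\end{proof}

\subsection{Proofs of applications}\label{sec3.2}

\begin{proof}[Proof of Theorem~\ref{t3}]
Here constants depend on $p$ and $R$, and $\|\cdot\|_q$ is the $L^q$ norm. Write $Y=Y_1$. A union bound over a $1/2$-net of the sphere gives $\P(|Y|>C_1\sqrt m)\leq e^{-m}$ for some $C_1$. Put $Y'=Y1_{\{|Y|\leq C_1\sqrt m\}}$. Let $X$ and $X'$ be the centered restrictions of $Y^{\otimes p}$ and $(Y')^{\otimes p}$ to $\mathcal I$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{trunc}
\big\||X-X'|\big\|_2\leq Cm^{p/2}e^{-m/4}\leq Ce^{-m/5},\qquad\E|X'|^2\leq Cm^p.
\end{equation}

Let $B$ be a $p$-tensor with $\|B\|_{H.S.}=1$, and view it as an $m^{p-1}\times m$ matrix with rows $b_i$. Then $|\langle B,(Y')^{\otimes p}\rangle|\leq(C_1\sqrt m)^{p-1}|BY|$. For $q\geq2$, Minkowski's inequality gives
\[
\big\||BY|\big\|_q^2\leq\sum_i\|b_i\cdot Y\|_q^2\leq Cq.
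\]
It follows that $X'$ is $K$-sub-Gaussian with $K^2=Cm^{p-1}$.

To prove \eqref{w1}, regard $X'$ as a vector in dimension $m^p$ by adding zeros, and rescale it by a constant so that its second moment is at most $4m^p$. Then apply \eqref{vh} and Proposition~\ref{p2} with $\kappa^2=Cm^{p-1}/n$, followed by \eqref{stab} and \eqref{trunc}.

For \eqref{w2} we may assume that $m$ exceeds a large constant, since the bound is trivial otherwise. Then \eqref{trunc} shows that all eigenvalues of $\Cov(X')$ are at least $1/(4R)$. Apply Theorem~\ref{t2} to $2\sqrt R\,X'$, for which $\ell\leq Cm^{p-1}\log(em)$, and conclude by \eqref{stab} and \eqref{trunc}.
\end{proof}

\begin{proof}[Proof of Remark~\ref{r2}]
In this example the summand $X$ is isotropic in dimension $d=\binom mp$, and it takes at most $2^m$ values. By \eqref{immse}, $\lambda d\{1-r_X(\lambda)\}/2\leq m\log2$, so $r_X(4m/d)\geq1/2$. Now \eqref{iid} gives $\Delta_n(X)\geq1/4-4mn/d$.
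\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
Let $X=X_k-\E X_k$, and write $u=u_+-u_-$ with $u_\pm\in[0,\infty)^d$ of disjoint supports. Under negative association, the mean of a product of nonnegative functions of distinct coordinates, all increasing or all decreasing, is at most the product of the means. With the Cauchy--Schwarz inequality and Hoeffding's lemma, this gives
\[
\E e^{u\cdot X}\leq\big(\E e^{2u_+\cdot X}\,\E e^{-2u_-\cdot X}\big)^{1/2}\leq e^{|u|^2/4}.
\]
By \eqref{vh}, Proposition~\ref{p2} applies with $\kappa^2=C_0^2/n$, and the result follows.
\end{proof}

\end{document}
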